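# Deterministic dynamic (1+ε)Δ-edge colouring in polylogarithmic worst-case time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains a ⌈(1+ε)Δ⌉-edge colouring of a fully dynamic graph in $\varepsilon^{-O(1)}\log^6 n$ worst-case time per update, for every degree bound Δ. The best previous deterministic bound was $2^{\tilde O(\sqrt{\log n})}$, amortized. We also maintain a (Δ+1)-edge colouring deterministically in $\mathrm{poly}(\Delta)\log^4 n$ worst-case time. The main tool adapts the lazy labels used for dynamic densest subgraph. It ranks the vertices so that a multi-step Vizing chain can always move to a lower rank.

## 1. Introduction

A simple graph $G$ on $n\ge2$ vertices starts empty and undergoes edge insertions and deletions. Its maximum degree never exceeds a given bound $\Delta\le n$. We want to store a proper edge colouring of $G$ explicitly at all times. We work on a word RAM.

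### Previous results

Bhattacharya, Chakrabarty, Henzinger and Nanongkai [BCHN18] maintain a (2Δ−1)-edge colouring deterministically in $O(\log\Delta)$ worst-case time. Below this greedy threshold, all known algorithms with polylogarithmic update time on general graphs are randomized.

| Source | Colours | Update time | Type |
|---|---|---|---|
| [DHZ19] | (1+ε)Δ, for $\Delta=\Omega(\varepsilon^{-2}\log^2n)$ | $O(\varepsilon^{-2}\log^7 n)$ amortized | randomized |
| [Chr23] | (1+ε)Δ | $O(\varepsilon^{-6}\log^9n\log^6\Delta)$ | randomized |
| [BCPS24a], [GP26] | (1+ε)Δ, for large enough Δ | poly(1/ε) expected | randomized, oblivious adversary |
| [HMRST26] | (1+ε)Δ, for large enough Δ | $(\Delta\log n)^{O(\log(1/\varepsilon))}$ amortized | randomized |
| [Chr26] | (1+ε)Δ | $2^{\tilde O(\sqrt{\log n})}$ amortized | deterministic |
| [Chr26] | Δ+1 | $(\Delta+1)^{\tilde O(\sqrt{\log n})}$ worst case | deterministic |

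Ghaffari and Peng [GP26] (November 2026) still cite Christiansen's bound [Chr26] for the deterministic problem. For graphs of arboricity α, one can use Δ+O(α) colours with deterministic polylogarithmic amortized time [BCPS24b, CRV24]. In general this does not beat 2Δ−1.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$ and every Δ, a proper ⌈(1+ε)Δ⌉-edge colouring can be maintained deterministically in $O(\varepsilon^{-C}\log^6 n)$ worst-case time per update, where $C$ is an absolute constant.

**Theorem 2.** A proper (Δ+1)-edge colouring can be maintained deterministically in $O(\Delta^{17}\log^4 n)$ worst-case time per update. Each update recolours $O(\Delta^6\log^2 n)$ edges.

Thus polylogarithmic update time below the greedy threshold needs neither randomization nor amortization. For fixed ε, Theorem 1 also improves on the randomized bounds of [DHZ19] and [Chr23]. The constant $C$ is large, and we have not optimized it. Section 6 removes the need to know Δ in advance.

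### Ideas and credit

Our starting point is the method of Li and Quanrud [LQ23] for dynamic directed densest subgraph, which builds on [SW20, CQ22]. They store lazy snapshots of degree counts, called labels, and refresh only the stalest few at each step. This keeps a local condition approximately true in worst-case time. A global bound follows because otherwise the level sets would grow geometrically for too many levels.

We apply this method to an auxiliary digraph that records where a truncated Vizing chain can move an uncoloured edge. The digraph has small in-degrees, while a long alternating path gives a vertex large out-degree. Lazy labels then yield $O(\log n)$ ranks such that every long path leads to many vertices of lower rank (Section 2). Descending through the ranks, with one step of look-ahead to avoid self-intersections, replaces the random choices of earlier algorithms (Section 4). An expander then reduces arbitrary Δ to poly(1/ε) in a constant number of stages (Section 5).

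Several other ingredients are known:

- Multi-step Vizing chains, the form of the fan lemma we use, and the observation that few chains reach a given vertex come from [GrP20, Ber22, Chr23, Chr26].
- Amortized level decompositions appear in [BHNT15]. They guide recolouring in sparse graphs in [BCPS24b, CRV24].
- Our bound on label errors is the "zeroing game" argument of [DS87].
- The search in Lemma 8 is from [BCHN18].

Everything we need is proved below, except the eigenvalue bound for one explicit expander.

## 2. Ranks from lazy labels

**Lemma 3.** Let $F$ be a directed multigraph on $n$ nodes that starts with no arcs and undergoes arc insertions and deletions. Suppose all in-degrees are always at most $d$, where $d\ge1$. Let $T=\lfloor\log_2n\rfloor+1$. In $O(dT)$ deterministic worst-case time per update, we can maintain ranks $h(u)\in\{1,\dots,T\}$ such that

$$\text{every node }u\text{ has fewer than }6dT\text{ arcs }u\to v\text{ with }h(v)\ge h(u).$$

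A rank can be read in $O(T)$ time.

*Proof.* Let $A_0$ be the set of all nodes. For each level $i=1,\dots,T$ and node $u$, store the exact number $c_i(u)$ of arcs from $u$ into $A_{i-1}$. Also store a label $\ell_i(u)$, initially 0. Define

$$A_i=\{u:\ell_i(u)\ge 2d+2dT\}.$$

These sets need not be nested. The *error* of $u$ at level $i$ is $|c_i(u)-\ell_i(u)|$.

When an arc is inserted or deleted, first adjust the counts of its tail. Then, for $i=1,\dots,T$ in order:

1. If a node has just entered or left $A_{i-1}$, adjust $c_i$ at the tails of its incoming arcs.
2. Choose one node $u$ of largest error at level $i$, and *refresh* it by setting $\ell_i(u)=c_i(u)$.

At most one node enters or leaves each $A_i$. Hence the counts at each level undergo at most $d+1\le 2d$ unit changes per update.

At each level, group the nodes of nonzero error by their error, and keep the nonempty groups in a sorted doubly linked list. A unit change or a refresh then takes $O(1)$ time, so an update takes $O(dT)$ time.

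*Errors stay small.* Fix a level, and let $m_j$ be the average of its $j$ largest errors at the end of an update. We show by induction on updates that

$$m_j\le 2d\Big(1+\sum_{t=j+1}^n\frac1t\Big)\qquad(1\le j\le n).$$

Let $j<n$. Just before the refresh, the $j+1$ largest errors have average at most $m_{j+1}+2d/(j+1)$, where $m_{j+1}$ refers to the previous update. The refresh zeroes the largest of them. The remaining $j$ have no larger average, which proves the bound for $j$.

For $j=n$, the refresh removes at least a $1/n$ fraction of the total error. The new average is therefore at most $(1-1/n)(2d+2d/n)\le2d$.

Taking $j=1$, every error is at most $2d\sum_{t=1}^n1/t\le2dT$.

*Level sets shrink.* The error bound gives

$$u\in A_i\Rightarrow c_i(u)\ge2d,\qquad u\notin A_i\Rightarrow c_i(u)<2d+4dT\le6dT.$$

Counting arcs from $A_i$ to $A_{i-1}$ gives $2d|A_i|\le d|A_{i-1}|$. Hence $A_T=\emptyset$.

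Define $h(u)=\min\{i\ge1:u\notin A_i\}$. If $h(u)=i$, then every $v$ with $h(v)\ge i$ lies in $A_{i-1}$, and $c_i(u)<6dT$. ∎

Here and below, the record of a vertex is created when the vertex is first used. Records are located from identifiers by balanced search trees and refer to each other by pointers. Unused vertices therefore cost nothing.

## 3. One Vizing step

In Sections 3 and 4, let $q=\Delta+1$. A *colouring* is a proper partial edge colouring with colours in $[q]$. Let $M(v)$ be the set of colours missing at $v$. It is never empty, and it has at least two elements if $v$ has an uncoloured edge. Write $N(x)$ and $N[x]$ for the open and closed neighbourhoods of $x$.

For a pair $K$ of distinct colours, the edges with colours in $K$ form vertex-disjoint paths and cycles. A vertex that misses a colour of $K$ is an end of one of these paths, possibly a path with no edges. If $z$ is such a vertex in a colouring χ, call $(z,K)$ a *start*, and write $P_\chi(z,K)$ for that maximal path, read from $z$. *Swapping* the two colours on a maximal path keeps the colouring proper.

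**Lemma 4.** Let ψ be a colouring whose only uncoloured edge is $xy$. Let $a\in M(y)$ and $b\in M(x)$ be distinct. In $O(q^2)$ time we can either complete the colouring by changing only edges at $x$, or find a start $(z,K)$ of one of two types:

- **Type A:** $z=x$ and $K\cap\{a,b\}=\emptyset$.
- **Type B:** $z\in N(x)\setminus\{y\}$ and $K=\{a,b\}$.

For this start, write $P=P_\psi(z,K)=v_0v_1\dots v_m$. Either of the following operations can then be performed.

- **Finish.** In $O(m+q)$ time, complete the colouring, changing only edges of $P$ and edges at $x$.
- **Cut at $j$,** for any $1\le j\le m-2$. In $O(j+q)$ time, uncolour $v_jv_{j+1}$, swap $v_0\dots v_j$, and then change only edges at $x$. The result is a colouring whose only uncoloured edge is $v_jv_{j+1}$.

*Proof.* A *fan* is a sequence of distinct neighbours $y_0=y,y_1,\dots,y_t$ of $x$ such that the colour of $xy_{i+1}$ is missing at $y_i$ for all $i<t$. If a colour $c$ is missing at both $x$ and $y_t$, we can *rotate the fan with $c$*: give each $xy_i$ with $i<t$ the old colour of $xy_{i+1}$, and give $xy_t$ the colour $c$. The result is proper, and all fan edges are coloured.

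If $M(x)\cap M(y)\ne\emptyset$, colour $xy$ and stop. Otherwise choose $\gamma\in M(x)\setminus\{b\}$ and $\delta_0\in M(y)\setminus\{a\}$. Note that $\gamma\ne a$.

Given $y_t$ and $\delta_t\in M(y_t)$, stop if $\delta_t\in M(x)\cup\{a,\delta_0,\dots,\delta_{t-1}\}$. Otherwise let $xy_{t+1}$ be the edge of colour $\delta_t$ at $x$, and choose any $\delta_{t+1}\in M(y_{t+1})$.

When we stop, the colours $\delta_0,\dots,\delta_{t-1}$ are distinct and lie outside $M(x)\cup\{a\}$. In particular $y_0,\dots,y_t$ is a fan. If $\delta_t\in M(x)$, rotate it with $\delta_t$. Two cases remain.

*Case A: $\delta_t=\delta_s=:\delta$ for some $s<t$.* Take $z=x$ and $K=\{\gamma,\delta\}$, which is disjoint from $\{a,b\}$. The path $P$ begins with the edge $xy_{s+1}$. No $\delta_i$ with $i<t$ and $i\ne s$ lies in $K$. The vertices $y_s$ and $y_t$ miss δ, so they are not interior vertices of $P$.

To finish, swap $P$, so that $x$ misses δ.

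- If $P$ does not end at $y_s$, then $y_s$ still misses δ. Rotate $y_0,\dots,y_s$ with δ.
- If $P$ ends at $y_s$, then $y_s$ now misses γ, which is the new colour of $xy_{s+1}$. So $y_0,\dots,y_t$ is a fan. The vertex $y_t$ is not on $P$ and still misses δ. Rotate this fan with δ.

To cut, uncolour $v_jv_{j+1}$ and swap $v_0\dots v_j$. Both $x$ and $y_s$ now miss δ. Rotate $y_0,\dots,y_s$ with δ.

*Case B: $\delta_t=a$.* Then $t\ge1$. Take $z=y_t$ and $K=\{a,b\}$. No $\delta_i$ with $i<t$ lies in $K$, so changes along $P$ preserve the fan. The vertices $x$ and $y$ are not interior vertices of $P$.

To finish, swap $P$, so that $z$ misses $b$.

- If $P$ does not end at $x$, then $x$ still misses $b$. Rotate the fan with $b$.
- If $P$ ends at $x$, then $x$ now misses $a$. The vertex $y$ is not on $P$ and still misses $a$. Colour $xy$ with $a$.

To cut, uncolour $v_jv_{j+1}$ and swap $v_0\dots v_j$. Both $x$ and $z$ now miss $b$. Rotate the fan with $b$. ∎

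## 4. Proof of Theorem 2

Set

$$d=q^3,\qquad T=\lfloor\log_2n\rfloor+1,\qquad L=24d^2T.$$

The *prefix* of a start $(z,K)$ in χ consists of the first $L+1$ vertices of $P_\chi(z,K)$, or all its vertices if there are fewer. Following the path edge by edge shows:

**Observation 5.** Let $Q$ be the prefix of $(z,K)$ in χ. Suppose that at each vertex of $Q$, each colour of $K$ is on the same edge in χ and χ′, or is missing in both. Then $(z,K)$ is also a start in χ′, with the same prefix.

### 4.1 The auxiliary digraph

Let φ be the stored colouring. Define a digraph $F$ on $V(G)$ as follows. For every start $(z,K)$ of φ, every $x\in N[z]$, and every $v\ne x$ in the prefix of $(z,K)$, add one arc $x\to v$. Let

$$\mathrm{Out}(x)=\{x\}\cup\{v:x\to v\text{ in }F\},\qquad \mathrm{In}(Z)=\{x:\mathrm{Out}(x)\cap Z\ne\emptyset\}.$$

Thus $\mathrm{Out}(x)$ contains the prefix of every start at a vertex of $N[x]$. Since every vertex misses a colour, $N[x]\subseteq\mathrm{Out}(x)$.

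Fix a vertex $v$. For each of the $\binom q2$ pairs $K$, it lies on at most one maximal $K$-path. That path has at most two ends $z$, and $|N[z]|\le q$. So $v$ has in-degree at most $q^2(q-1)\le d-1$. Consequently

$$|\mathrm{In}(Z)|\le d|Z|\quad\text{for every vertex set }Z.\tag{1}$$

We maintain the ranks $h$ of Lemma 3 on $F$.

**Lemma 6.** Colouring or uncolouring one edge requires $O(q^2L)$ arc updates in $F$. Inserting or deleting an uncoloured edge requires $O(q^3L)$ arc updates. The updates can be found within the same time bounds, and all in-degrees stay at most $d$ while they are performed.

*Proof.* Store with each start the list of its at most $q(L+1)$ arcs. Inserting or deleting an uncoloured edge $uv$ affects only the lists of the $O(q^2)$ starts at $u$ and $v$.

Suppose $uv$ gains or loses a colour $c$. Of the two colourings involved, let χ be the one in which $uv$ is uncoloured. Only pairs $K\ni c$ are affected. For such a pair, $u$ and $v$ are ends of maximal $K$-paths in χ.

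By Observation 5, an affected start $(z,K)$ either has $z\in\{u,v\}$, or has $z$ at the other end of one of these paths, at most $L$ steps away. So at most $4q$ starts are affected, and they can be found in $O(qL)$ time.

Delete all old arcs of affected starts before inserting any new ones. Each intermediate digraph is then a subgraph of the old or the new $F$. ∎

### 4.2 The update algorithm

To delete an edge, uncolour it and remove it.

To insert an edge $x_0y_0$, first add it uncoloured and update $F$ and $h$. Now **freeze** φ, $F$ and $h$. Throughout the following rounds, Out and In refer to this frozen digraph.

Start with $\psi_0=\varphi$ and $Z_0=\emptyset$. Choose distinct colours $a_0\in M(y_0)$ and $b_0\in M(x_0)$. Round $i=0,1,\dots$ proceeds as follows.

1. Apply Lemma 4 to $\psi_i,x_i,y_i,a_i,b_i$. Stop if it completes the colouring. Otherwise it returns a start $(z_i,K_i)$, with path $P_i=v_0\dots v_m$ in $\psi_i$.
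2. Follow at most $2L+1$ edges of $P_i$. If $m\le2L$, finish and stop.
3. Set $Z_{i+1}=Z_i\cup N[x_i]\cup\{v_0,\dots,v_L\}$. Choose $j\in\{1,\dots,L-1\}$ such that
   - **(S1)** $h(v_j)<h(x_i)$;
   - **(S2)** $v_j\notin\mathrm{In}(Z_i\cup N[x_i])$;
   - **(S3)** $|\mathrm{Out}(v_j)\cap\mathrm{In}(Z_{i+1})|\le L/4$.
4. Cut at $j$ to obtain $\psi_{i+1}$. Set $x_{i+1}=v_j$ and $y_{i+1}=v_{j+1}$. Let $b_{i+1}$ and $a_{i+1}$ be the colours of $K_i$ now missing at $v_j$ and $v_{j+1}$, respectively.

Condition (S1) makes progress. Condition (S2) keeps the next path away from earlier changes. Condition (S3) ensures that (S2) can be met again in the next round.

Step 4 is well defined. After the uncolouring and the swap, $v_j$ and $v_{j+1}$ miss different colours of $K_i$. Both vertices lie in $\mathrm{Out}(v_j)$, so by (S2) they lie outside $N[x_i]$. The changes at $x_i$ therefore do not affect them. In particular $\{a_{i+1},b_{i+1}\}=K_i$.

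**Lemma 7.** An index $j$ as in step 3 always exists, and there are at most $T$ rounds.

*Proof.* By (S1), any round $i$ that is reached has $1\le h(x_i)\le T-i$, so $i+1\le T$. We prove the following invariants by induction.

- **(I1)** Every edge on which $\psi_i$ and φ differ has both ends in $Z_i$.
- **(I2)** $|\mathrm{Out}(x_i)\cap\mathrm{In}(Z_i)|\le L/4$.
- **(I3)** If round $i$ returns a start $(z_i,K_i)$, then its prefix in $\psi_i$ is contained in $\mathrm{Out}(x_i)$.

All three hold for $i=0$. Assume that they hold for $i$ and that step 3 is reached.

*The index exists.* By (I3), the $L-1$ distinct candidates $v_1,\dots,v_{L-1}$ lie in $\mathrm{Out}(x_i)$. By Lemma 3, at most $6dT$ of them violate (S1). By (I2) and (1), at most $L/4+dq$ of them violate (S2).

For (S3), note that $|Z_{i+1}|\le T(q+L+1)\le2TL$. Applying (1) twice,

$$\sum_{v}|\mathrm{Out}(v)\cap\mathrm{In}(Z_{i+1})|=\sum_{w\in\mathrm{In}(Z_{i+1})}|\mathrm{In}(\{w\})|\le 2d^2TL.$$

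So at most $8d^2T$ vertices of the whole graph violate (S3). The number of excluded candidates is at most

$$6dT+6d^2T+dq+8d^2T\le21d^2T<L-1.$$

*The invariants persist.* The cut changes only edges with both ends in $N[x_i]$ or both ends in $\{v_0,\dots,v_L\}$. This gives (I1) for $i+1$. Condition (S3) is exactly (I2) for $i+1$.

For (I3), write $x'=x_{i+1}$, and let $(z',K')$ be the start returned in round $i+1$. Put

$$W=Z_i\cup N[x_i],\qquad S=\{v_0,\dots,v_{j+1}\}.$$

We use three facts.

- **(a)** $\mathrm{Out}(x')\cap W=\emptyset$, by (S2). In particular $z'\notin W$, since $z'\in N[x']$.
- **(b)** On edges at a vertex outside $W$, the colourings φ and $\psi_i$ agree, by (I1).
- **(c)** On edges at a vertex outside $W$, the colourings $\psi_i$ and $\psi_{i+1}$ differ only along $v_0\dots v_{j+1}$. These changes involve no colour outside $K_i$.

Suppose $(z',K')$ has type A, so $K'\cap K_i=\emptyset$. By (b) and (c), the colours of $K'$ are placed identically in φ and $\psi_{i+1}$ at every vertex outside $W$. So $(z',K')$ is a start of φ. Its prefix in φ lies in $\mathrm{Out}(x')$, and hence avoids $W$. By Observation 5, this is also its prefix in $\psi_{i+1}$.

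Suppose $(z',K')$ has type B, so $K'=K_i$ and $z'\notin\{v_j,v_{j+1}\}$. We first check that $z'\notin S$. We have $z'\ne v_0$, because $v_0\in N[x_i]\subseteq W$. Any $v_s\notin W$ with $0<s<j$ sees both colours of $K_i$ in $\psi_{i+1}$, whereas $z'$ does not.

Hence $z'\notin W\cup S$, and by (b) and (c), $(z',K_i)$ is a start of φ. Let $Q\subseteq\mathrm{Out}(x')$ be its prefix in φ. By (a), (b) and Observation 5, $Q$ is also its prefix in $\psi_i$.

The maximal path $P_{\psi_i}(z',K_i)$ is either vertex-disjoint from $P_i$ or, since $z'\ne v_0$, the reverse of $P_i$. In the second case $Q=\{v_m,\dots,v_{m-L}\}$, and $m-L>L\ge j+1$. In both cases $Q\cap S=\emptyset$. By (a), (c) and Observation 5, $Q$ is also the prefix in $\psi_{i+1}$. This proves (I3). ∎

### 4.3 Running time

Each round changes at most $2L+q$ edges. So an insertion changes $O(TL)=O(\Delta^6\log^2n)$ edges.

In step 3, scan incoming arcs to mark the two In-sets. Then scan the incoming arcs of each vertex of $\mathrm{In}(Z_{i+1})$, ignoring repeated tails, to compute the counts in (S3). Including the rank queries, this takes $O(d^2TL)$ time per round.

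The rounds modify the colouring in place and log their changes. When they end, undo the changes and replay their net effect: first uncolour every changed edge, then give each its final colour. Every intermediate colouring is proper. During the replay, update $F$ and $h$ by Lemmas 6 and 3.

The replay dominates the running time. It costs

$$O(TL)\cdot O(q^2L)\cdot O(dT)=O(q^2d^5T^4)=O(\Delta^{17}\log^4n).$$

This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We partition the edges into groups of maximum degree poly(1/ε) and give each group its own palette. A first, crude partition wastes a factor of two. We split its parts evenly using Theorem 2 and mix the pieces along an expander. After this, each vertex has only a small total overflow, which we place greedily.

### 5.1 Two tools

**Lemma 8** ([BCHN18]). Initially empty subsets of $[k]$, where $k\le n$, can be stored so that each of the following takes $O(\log n)$ time:

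- inserting or deleting an element;
- given two sets $X,Y$ with $|X|+|Y|<k$, finding an element of $[k]\setminus(X\cup Y)$.

*Proof.* Store each set as a binary trie over a fixed recursive halving of $[k]$, with subtree counts. If an interval $I$ satisfies $|X\cap I|+|Y\cap I|<|I|$, then so does one of its two parts. Descend to a singleton. ∎

We also use the Margulis–Gabber–Galil expander [HLW06, Construction 8.1 and Theorem 8.2]. For every positive integer $s$, four explicit affine permutations of $\mathbb Z_s^2$ and their inverses define an 8-regular multigraph. All its adjacency eigenvalues on mean-zero functions are at most $5\sqrt2$.

Add eight copies of the identity permutation. On mean-zero functions, the operator that averages over these 16 permutations has all eigenvalues in $[0,0.95]$.

Identify $\mathbb Z_s^2$ with $[k]$, where $k=s^2$. Let $\pi_1,\dots,\pi_r$ be all $r=16^t$ compositions of $t$ of these permutations. Each can be evaluated in $O(t)$ time. For $f:[k]\to\mathbb R$ with mean μ, the function $\bar f(g)=\frac1r\sum_{j=1}^rf(\pi_j^{-1}(g))$ satisfies

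$$\|\bar f-\mu\|_2\le0.95^t\,\|f-\mu\|_2\le0.95^t\,\|f\|_2.\tag{2}$$

### 5.2 Parameters

Let $\eta=\varepsilon/7$, and let $t$ be the least integer with $0.95^t\le\eta^2/8$. Then $r=16^t$ is polynomial in $1/\varepsilon$, and $r-1\ge4/\eta$. Put $D_0=2r/\eta$.

If $\Delta<D_0$, Theorem 2 already suffices, since $\Delta+1\le\lceil(1+\varepsilon)\Delta\rceil$. Otherwise set

$$k=\big\lfloor\sqrt{\Delta/D_0}\big\rfloor^2,\qquad D=\lceil\Delta/k\rceil,\qquad R=\lceil\eta D\rceil.$$

Then $D_0\le\Delta/k\le4D_0$. Hence $D$ is polynomial in $1/\varepsilon$, and

$$r\le\eta D/2,\qquad \Delta\le kD\le(1+\eta)\Delta.\tag{3}$$

### 5.3 Preferred groups

**Blocks.** Partition the edges into $k$ *blocks*, each of maximum degree at most $2D$. When an edge $uv$ arrives, $u$ has degree $2D$ in at most $(\Delta-1)/(2D)<k/2$ blocks. The same holds for $v$. Lemma 8 therefore finds a block with room at both ends. An edge never changes its block.

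**Clones.** For each vertex $v$ and block $b$, keep the edges of $b$ at $v$ in an array without gaps. Attach the edge in position $p\ge1$ to the *clone* $(v,b,\lceil p/(r-1)\rceil)$. Doing this at both ends of every edge gives a simple graph $G'$ with maximum degree at most $r-1$, on at most $4n^2$ possible vertices.

When an edge is deleted, move the last edge of each of its two arrays into the gap. Thus one update of $G$ causes $O(1)$ updates of $G'$, and we perform the deletions first. Use Theorem 2 to maintain an $r$-edge colouring of $G'$.

An edge in block $b$ that has colour $j$ in $G'$ is given the *preferred group* $\pi_j(b)\in[k]$. Let $\tau_v(g)$ be the number of edges at $v$ that prefer group $g$.

**Lemma 9.** After every update, every vertex $v$ satisfies

$$\sum_{g\in[k]}\max\{0,\ \tau_v(g)-(D+R)\}\le\eta^2kD/4.$$

*Proof.* Let $f(b)$ be the degree of $v$ in block $b$. Then $0\le f\le2D$, and the mean of $f$ is $\mu\le\Delta/k\le D$.

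In block $b$, the edges at $v$ use $\lceil f(b)/(r-1)\rceil$ clones, and each clone sees each colour at most once. Therefore

$$\tau_v(g)\le\sum_{j=1}^r\Big(\frac{f(\pi_j^{-1}(g))}{r-1}+1\Big)=\bar f(g)+\frac{\bar f(g)}{r-1}+r\le\bar f(g)+\eta D.$$

The last step uses $\bar f\le2D$, $r-1\ge4/\eta$ and (3). It follows that $\tau_v(g)-(D+R)\le\bar f(g)-\mu$.

By Cauchy–Schwarz and (2), the sum in the lemma is at most

$$\sqrt k\,\|\bar f-\mu\|_2\le\sqrt k\cdot\frac{\eta^2}8\cdot2D\sqrt k=\eta^2kD/4.\qquad∎$$

### 5.4 Final groups

For each $g$, the vertex $v$ *accepts* $\min\{\tau_v(g),D+R\}$ of its edges that prefer $g$, and *rejects* the rest. By Lemma 9, each vertex rejects at most $\eta^2kD/4$ edges in total. We keep lists of accepted and rejected edges. Adding, removing or changing one preference then changes $O(1)$ of these decisions.

An edge is *regular* if both its ends accept it, and *irregular* otherwise.

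Give each pair $(v,g)$ a total of $D+R$ *main seats* and $R$ *reserve seats*. Every edge is placed in one final group, where it occupies one seat at each end. We maintain two rules:

- A regular edge is in its preferred group and occupies two main seats.
- An irregular edge may be in any group. It occupies a reserve seat at one end that rejects it, and a main seat at its other end.

After an update of $G$, first bring all preferences and acceptance decisions up to date. Unseat the deleted edge, if there is one, and every edge whose preference or acceptance changed. An inserted edge starts unseated. All edges still seated obey the rules. Now make two passes.

**Pass 1: seat the unseated regular edges.** Suppose such an edge $e$ needs a main seat at $(v,g)$ and all are occupied. The vertex $v$ accepts at most $D+R$ edges that prefer $g$, and $e$ is one of them. So some occupant is irregular. Unseat that edge at both its ends, and give its seat to $e$. Each regular edge displaces at most two edges, and only irregular ones.

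**Pass 2: seat the unseated irregular edges.** Let $uv$ be such an edge, rejected by $v$. The number of groups in which $u$ has no free main seat is at most

$$\frac{\Delta}{D+R}\le\frac{k}{1+\eta}\le\Big(1-\frac\eta2\Big)k.$$

Only edges rejected by $v$ occupy its reserve seats. So the number of groups in which $v$ has no free reserve seat is at most

$$\frac{\eta^2kD}{4R}\le\frac{\eta k}4.$$

The two bounds sum to less than $k$. Lemma 8 therefore finds a group in which both seats are free. No edge is displaced in this pass.

The number of edges that change final group is thus at most a constant times the number of preferences added, removed or changed. Each costs $O(D+\log n)$ time.

### 5.5 Colouring the groups

Each final group has maximum degree at most $D+2R$. Apply Theorem 2 to the disjoint union of the groups, viewed as a graph on $V(G)\times[k]$. When edges change groups, perform all deletions before the insertions, so that the degree bound always holds.

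Colour each edge of $G$ by the pair consisting of its group and its colour within that group. This colouring is proper. By (3), the number of colours is

$$k(D+2R+1)\le k(D+2\eta D+3)\le(1+3\eta)(1+\eta)\Delta\le(1+\varepsilon)\Delta.$$

An update of $G$ takes $O(r^{17}\log^4n)$ time in $G'$ and changes $O(r^6\log^2n)$ preferences. It therefore causes $O(r^6\log^2n)$ updates to the final groups, each taking $O(D^{17}\log^4n)$ time. Since $r$ and $D$ are polynomial in $1/\varepsilon$, the total is $O(\varepsilon^{-C}\log^6n)$ in the worst case. This proves Theorem 1. ∎

## 6. Following the current maximum degree

As in [DHZ19, Chr26], the known degree bound can be removed by keeping several colourings and a pointer to the valid one.

**Corollary 10.** Let $\Delta^*$ denote the current maximum degree. With no degree bound given in advance, a ⌈(1+ε)Δ\*⌉-edge colouring can be maintained deterministically in $O(\varepsilon^{-C-1}\log^7n)$ worst-case time per update. The colour of an edge is read through the pointer in $O(\log n)$ time.

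*Proof.* Let $\varepsilon'=\varepsilon/3$. Define caps $\Delta_1=1$ and $\Delta_{j+1}=\min\{n,\lfloor(1+\varepsilon')\Delta_j\rfloor+1\}$, stopping at $n$. There are $O(\varepsilon^{-1}\log n)$ caps.

For each $j$, every vertex $v$ marks $\min\{\deg v,\Delta_j\}$ of its edges. Let $G_j$ consist of the edges marked at both ends. One update of $G$ causes $O(1)$ updates of $G_j$. Run Theorem 1 on each $G_j$ with parameters $\Delta_j$ and $\varepsilon'$.

Point to the least $j$ with $\Delta_j\ge\Delta^*$. Then $G_j=G$. If $G$ has an edge, minimality gives $\Delta_j\le(1+\varepsilon')\Delta^*$. So this copy uses at most $\lceil(1+\varepsilon')^2\Delta^*\rceil\le\lceil(1+\varepsilon)\Delta^*\rceil$ colours. ∎

Whether Δ+1 colours can be maintained in polylogarithmic time for all Δ remains open, even with randomization.
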